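\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\inv}{^{-1}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
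\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\U}{U}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}

\begin{document}
\title[Subgroups that admit a multiplicity one theorem]
{On the subgroups that admit a multiplicity one theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the multiplicity one theorems for $p$-adic groups.
Let $G$ be absolutely simple and adjoint, and let $H$ be any proper algebraic
subgroup, reductive or not. The irreducible unitary representations of $G$
restrict to $H$ with bounded multiplicity if and only if
$\dim H+\ind H=\dim G-\rank G$, and this happens exactly when $G$ is
classical and $H$ is, infinitesimally, the stabilizer of a vector or a line.
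For any other $H$, every single generic unitary representation has unbounded
multiplicities. For a classical group, restriction to the stabilizer of a
vector, isotropic or not, is multiplicity free. The converse rests on a
$p$-adic substitute for invariant differential operators: bounded
multiplicity forces $H$-invariant functions to Poisson commute on the wave
front set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper determines the subgroups of a simple $p$-adic group for which a
multiplicity one theorem is possible. Its starting point is the work of Adler
and Prasad \cite{ap}, which contains theorems of two kinds. Those of the
first kind concern a subgroup containing the derived group, such as
$\Sp(2n)\subset\GSp(2n)$. There the multiplicities are always bounded,
although for other quasi-split groups they can exceed one \cite{ap2}. The
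second kind concerns a subgroup of smaller dimension: following Baruch and
Rallis \cite{br}, they restrict from $\GSp(4)$ to the Jacobi group. Theorems
of the second kind are now known in every rank, by the work of Aizenbud,
Gourevitch, Rallis and Schiffmann \cite{agrs} and of Sun \cite{sun}. An older
one is Bernstein's theorem on the mirabolic subgroup of $\GL(n)$ \cite{be}.
In each case the subgroup is the stabilizer of a vector, and often it is not
reductive. We show that the list is essentially complete.

Some notation is needed to state the results. Let $k$ be a finite extension
of $\Q_p$, for any prime $p$. We use the same letter for an algebraic group
and its group of $k$-points, and the corresponding German letter for its Lie
algebra. For a unitary representation $\Pi$ of a group, put
$$
m(\Pi)=\sup\{\,d \mid \sigma^{\oplus d}\subset\Pi
\text{ for some nonzero unitary }\sigma\,\}.
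$$
For a group of type I, this is the essential supremum of the multiplicities
in the direct integral decomposition of $\Pi$. We have $m(\Pi)\le1$ exactly
when the commutant of $\Pi$ is abelian.

Let $E$ be $k$, a quadratic extension of $k$, or $k\times k$. Let $V$ be a
free $E$-module of finite rank with a non-degenerate hermitian or
skew-hermitian form. Its isometry group $\U(V)$ is orthogonal, symplectic,
unitary or general linear. In the last case $V=W\times W^*$ and
$\U(V)=\GL(W)$. The known theorems take the following uniform shape for
unitary representations.

\begin{thm}
\label{thm:vector}
Let $v\in V$ be nonzero. If $V$ is an orthogonal plane, assume that $v$ is
not isotropic. Then $m(\pi|_{\U(V)_v})=1$ for every irreducible unitary
representation $\pi$ of $\U(V)$, where $\U(V)_v$ is the stabilizer of $v$.
\end{thm}

We deduce this from the results on invariant distributions in
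\cite{agrs,sun}, by the method of \cite{be}. Our main theorem is the
converse. Recall that the \emph{index} $\ind\fh$ of a Lie algebra is the
least dimension of the stabilizer of an element of $\fh^*$.

\begin{thm}
\label{thm:main}
Let $G$ be an absolutely simple adjoint group over $k$, and $H$ any proper
algebraic $k$-subgroup. The following are equivalent.
\begin{enumerate}[(a)]
\item $m(\pi|_H)$ is bounded as $\pi$ runs over the irreducible unitary
representations of $G$.
\item $m(\pi|_H)$ is bounded as $\pi$ runs over the irreducible supercuspidal
representations of $G$.
\item $\dim\fh+\ind\fh=\dim\fg-\rank\fg$.
\item Over $\bar k$ there is an isomorphism of $\fg$ with $\fsl(W)$,
$\fso(W)$ or $\fsp(W)$ under which $\fh$ is the stabilizer of $w$ or of the
line $\bar kw$. Here $w$ is a nonzero vector of $W$ or, in the case of
$\fsl(W)$, possibly an endomorphism of $W$ of rank one.
\end{enumerate}
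If $G$ is quasi-split, these are also equivalent to:
\begin{enumerate}
\item[(e)] $m(\pi|_H)<\infty$ for at least one generic irreducible unitary
representation $\pi$ of $G$.
\end{enumerate}
\end{thm}

Thus a generic unitary representation of an exceptional group has unbounded
multiplicities on every proper algebraic subgroup. For reductive subgroups we
prove the same dichotomy in the usual language of $\Hom$ spaces, with no
assumption of unitarity.

\begin{thm}
\label{thm:hom}
In the situation of theorem~\ref{thm:main}, let $G$ be quasi-split and $H$
reductive. Let $\pi$ be any generic irreducible admissible representation of
$G$. Then $\dim\Hom_H(\pi,\sigma)$ is bounded, as $\sigma$ runs over the
irreducible admissible representations of $H$, if and only if $(\fg,\fh)$ is
isomorphic over $\bar k$ to $(\fsl_n,\fgl_{n-1})$ or $(\fso_n,\fso_{n-1})$.
\end{thm}

For compact Lie groups, the corresponding classification is due to Kr\"amer
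\cite{kr}. Kobayashi and Oshima \cite{ko} extended it to reductive subgroups
of real reductive groups. Kitagawa \cite{ki} then showed, for such pairs,
that an individual representation has bounded multiplicities exactly when the
invariant polynomials Poisson commute on its associated variety. This is an
instance of a principle of Guillemin and Sternberg \cite{gs}. Kitagawa's proof
uses the action of the centralizer of $H$ in the enveloping algebra on the
multiplicity spaces.

A $p$-adic group has no such operators. We find a replacement: an invariant
function on $\fg^*$ gives an $H$-intertwining operator on a suitable
subrepresentation, and two functions with nonzero Poisson bracket give a large
finite Heisenberg group of such operators. Write $c_\cO(\pi)$ for the
coefficient of the nilpotent orbit $\cO\subset\fg^*$ in the local character
expansion of $\pi$ \cite{hc}.

\begin{thm}
\label{thm:poisson}
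Let $G$ be a connected reductive $k$-group, $H$ an algebraic subgroup, and
$\pi$ an irreducible unitary representation of $G$ with $m(\pi|_H)<\infty$.
Let $\cO$ be maximal among the orbits with $c_\cO(\pi)\ne0$. If $f_1,f_2$ are
$H$-invariant rational functions on $\fg^*$ that are regular at
$\xi\in\cO$, then $\{f_1,f_2\}(\xi)=0$.
\end{thm}

Two more ingredients are needed because $H$ is arbitrary. The invariants of a
non-reductive group could degenerate along the nilpotent cone, and we rule
this out locally by a properness theorem (proposition~\ref{prop:wander}). We
must also solve the equation in (c) among all subalgebras, where Kr\"amer's
theorem covers only the reductive ones.

\begin{remark}
The proofs that (b) or (e) implies (c) and (d) apply to any absolutely almost
simple $G$. Theorem~\ref{thm:main} classifies pairs of Lie algebras; it does
not compute the exact bound for each pair of groups. We do not treat
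archimedean fields or fields of positive characteristic.
\end{remark}

The positive results are in \S\ref{sec:vector}. The plan for the converse is
explained in \S\ref{sec:strategy}. We construct the intertwining operators in
\S\ref{sec:operators}, prove the properness theorem in \S\ref{sec:wander},
and classify the subalgebras in \S\ref{sec:class}. The proofs are finished in
\S\ref{sec:completed}.

\section{Restriction to the stabilizer of a vector}
\label{sec:vector}

\subsection{Generalities}
By the structure theory of von Neumann algebras, $m(\Pi)$ is the supremum of
the dimensions of the irreducible representations of the commutant of $\Pi$.
This gives the first two of the following properties.
\begin{enumerate}[(M1)]
\item Restriction to a subgroup does not decrease $m$.
\item $m(\Pi_1\oplus\Pi_2)\le m(\Pi_1)+m(\Pi_2)$.
\item Restriction to a subgroup of index two at most doubles $m$.
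\end{enumerate}
The third follows from the second, since inducing the restriction of $\Pi$
gives the sum of $\Pi$ and a twist of $\Pi$.

\subsection{Proof of theorem~\ref{thm:vector}}
Put $G=\U(V)$. If $V=W\times W^*$ and one component of $v$ is zero, then $G_v$
is a mirabolic subgroup, and $\pi|_{G_v}$ is irreducible by \cite{be}. So we
assume that $Ev$ is free over $E$. By Witt's theorem, the orbit $O=Gv$
consists of all $u$ such that $Eu$ is free and
$\langle u,u\rangle=\langle v,v\rangle$.

The orbit carries a $G$-invariant measure $du$ which is finite on bounded
subsets of $V$. In the symplectic case take Haar measure. Otherwise take the
measure induced by Haar measures on the fiber of
$u\mapsto\langle u,u\rangle$. If $v$ is not isotropic, then $O$ is closed and
there is nothing to check. If $v$ is isotropic and $E$ is a field, then
$O\cup\{0\}$ is closed, and $t\in k^\times$ multiplies the measure by
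$|t|^{\dim_kV-2}$. If $v$ is isotropic and $E=k\times k$, then
$(t_1,t_2)$ multiplies it by $|t_1t_2|^{\dim W-1}$. The exponents are
positive, so finiteness follows by summing geometric series.

By \cite[Chapter 4]{mvw} there is a $k$-linear automorphism $s$ of $V$ with
$\langle su,su'\rangle=\langle u',u\rangle$ for all $u,u'$. It preserves $O$,
so after multiplying it by an element of $G$ we may assume $sv=v$. It
preserves $du$, since $s^2\in G$. Put $\tau(x)=sx\inv s\inv$ for $x\in G$. We
use the following result, which is \cite[Theorem D]{sun} for generalized
functions that do not depend on the central variable of the Jacobi group.
Outside the symplectic case it rests on \cite{agrs}.

\begin{thm}
\label{thm:sun}
A distribution on $G\times V$ that is invariant under all the maps
$(x,u)\mapsto(gxg\inv,gu)$, $g\in G$, is invariant under
$(x,u)\mapsto(\tau(x),sxu)$.
\end{thm}

Let $A$ be a bounded operator commuting with $\pi(G_v)$. For $u=gv$ put
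$A_u=\pi(g)A\pi(g)\inv$. For $\varphi\in C_c^\infty(V)$, the integral
$A_\varphi=\int_O\varphi(u)A_u\,du$ is a bounded operator. Since $\pi$ is
admissible, the formula
$$
T(f\otimes\varphi)=\tr\bigl(A_\varphi\,\pi(f)\bigr)
$$
defines a $G$-invariant distribution on $G\times V$.

We claim that $T$ is also invariant under $(x,u)\mapsto(x,xu)$. It is enough
to test this on $1_{Kx_0}\otimes\varphi$, where $K$ is a compact open subgroup
fixing $\varphi$. The pullback of this function is
$1_{Kx_0}(x)\varphi(x_0u)$. Let $e_K$ be the projection on the $K$-fixed
vectors, which commutes with $A_\varphi$. Up to the volume of $K$, the value
of $T$ on the pullback is
\begin{align*}
\tr\bigl(\pi(x_0)\inv A_\varphi\pi(x_0)e_K\pi(x_0)\bigr)
&=\tr\bigl(A_\varphi\pi(x_0)e_K\bigr)\\
&=\tr\bigl(A_\varphi e_K\pi(x_0)\bigr),
\end{align*}
which proves the claim.

By theorem~\ref{thm:sun}, $T$ is therefore invariant under
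$(x,u)\mapsto(\tau(x),su)$. For fixed $f$, the function
$u\mapsto\tr(A_u\pi(f))$ is locally constant on $O$. Shrinking the support of
$\varphi$ to $v$ gives
\begin{equation}
\label{eq:trace}
\tr\bigl(A\pi(f)\bigr)=\tr\bigl(A\pi(f\circ\tau)\bigr)
\qquad\text{for all } f\in C_c^\infty(G).
\end{equation}
For $A=1$, this says that $x\mapsto\pi(sxs\inv)$ has the same character as the
complex conjugate of $\pi$. Hence there is an anti-unitary operator $J$ with
$J\pi(x)J\inv=\pi(sxs\inv)$. The map $B\mapsto B^t=JB^*J\inv$ is linear,
reverses products and preserves traces, and $\pi(f\circ\tau)^t=\pi(f)$. So
\eqref{eq:trace} becomes $\tr(A\pi(f))=\tr(A^t\pi(f))$. The operators $\pi(f)$
include all rank one operators formed from smooth vectors, and thus $A=A^t$.
If $A'$ is a second operator commuting with $\pi(G_v)$, then
$AA'=(AA')^t=A'A$. \qed

\subsection{Condition (d) implies condition (a)}
\label{sec:d-to-a}
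One of the subalgebras in (d) needs a separate argument. Let
$P_n\subset\GL(n)$ be the mirabolic subgroup, $n\ge2$, and put
$P_n^1=P_n\cap\SL(n)$.

\begin{lemma}
\label{lem:mirabolic}
If $\rho$ is an irreducible unitary representation of $P_n$, then
$m(\rho|_{P_n^1})=1$.
\end{lemma}

\begin{proof}
Apply Mackey theory to $P_n=\GL(n-1)\ltimes k^{n-1}$. If $\rho$ factors
through $\GL(n-1)$, use Tadi\'c's theorem that restriction to $\SL(n-1)$ is
multiplicity free; see \cite[Theorem 1.3]{ap}. Otherwise $\rho$ is induced
from $\rho'\otimes\theta$, with $\theta$ a nontrivial character of $k^{n-1}$
and $\rho'$ an irreducible representation of its stabilizer $P_{n-1}$. For
$n=2$ the restriction is $L^2(k)$. For $n\ge3$, the group $\SL(n-1)$ is
transitive on nontrivial characters. Hence $\rho|_{P_n^1}$ and
$\rho'|_{P_{n-1}^1}$ have isomorphic commutants, and we use induction.
\end{proof}

Now let $(G,H)$ satisfy (d). We claim that one of the following holds:
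\begin{enumerate}[(i)]
\item $G$ is the adjoint group of the identity component $\U(V)^\circ$ of a
classical group, and $\fh$ contains the image of $\Lie\U(V)_v$ for some
$v\ne0$;
\item $G=\PGL(n)$ and $\fh$ is the image of $\Lie P_n^1$.
\end{enumerate}

In type $A_1$, take $V=\fg$ with the Killing form, and any nonzero
$v\in\fh$.

Next suppose that $\fg_{\bar k}=\fso(W)$ or $\fsp(W)$ in (d), with rank at
least two. There is a unique $\fh$-stable line $\bar kw$ in $W$. Each Galois
conjugate of the representation $W$ differs from it by a diagram automorphism
and has an $\fh$-stable line. It is therefore isomorphic to $W$, since in type
$D_4$ the half-spin representations have no such line. Normalizing these
isomorphisms to fix $w$ gives a descent datum. So $W$ and $w$ descend to $k$,
as does a multiple of the form, and (i) holds.

Finally let $\fg_{\bar k}=\fsl(W)$, with $\dim W\ge3$. In $W$ there is at most
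one $\fh$-stable line and at most one $\fh$-stable hyperplane, and at least
one of the two exists. By the same argument, $W$ descends to any field over
which $G$ is an inner form. If $G$ is inner over $k$, then $G=\PGL(n)$, the
stable subspaces are rational, and (i) or (ii) holds. If $G$ is outer, it is
the adjoint group of a hermitian space $V$ over a quadratic extension $E$.
Conjugation exchanges lines and hyperplanes, so $\fh$ stabilizes a line $Ev$
and the hyperplane $v^\perp$. Then $\fh$ contains the stabilizer of the
endomorphism $u\mapsto\langle u,v\rangle v$, and (i) holds.

In case (ii), condition (a) follows from Bernstein's theorem,
lemma~\ref{lem:mirabolic} and (M1). In case (i), the image of $\U(V)^\circ$ in
$G$ is normal and of finite index. So $\pi$ pulls back to a sum of a bounded
number of irreducible representations of $\U(V)^\circ$. Each is contained in
the restriction of an irreducible unitary representation of $\U(V)$. The
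stabilizer of $v$ in $\U(V)^\circ$ is connected, so it maps into $H$, and it
has index at most two in $\U(V)_v$. Now (a) follows from
theorem~\ref{thm:vector} and (M1)--(M3).

\section{General strategy for proving the converse}
\label{sec:strategy}

For a Lie algebra $\fq$, put
$$
b(\fq)=\tfrac12(\dim\fq+\ind\fq).
$$
Call $\eta\in\fq^*$ \emph{regular} if its stabilizer $\fq_\eta$ has dimension
$\ind\fq$. For such $\eta$, the number $b(\fq)$ is the dimension of a maximal
isotropic subspace of $\fq$ for the form $\eta([X,Y])$. Write $r=\rank\fg$ and
$N=\frac12(\dim\fg-r)$. Condition (c) says that $b(\fh)=N$.

The ideal in the next lemma is the Frobenius semiradical of Ooms \cite{oo}.

\begin{lemma}
\label{lem:monotone}
If $\fq'\subset\fq$, then $b(\fq')\le b(\fq)$. If equality holds, then $\fq'$
contains the ideal spanned by the $\fq_\eta$ for regular $\eta$. In particular
the inequality is strict if $\fq$ is reductive and $\fq'\ne\fq$.
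\end{lemma}

\begin{proof}
A generic $\eta\in\fq^*$ is regular and has regular restriction to $\fq'$.
This gives the inequality. In the case of equality, a maximal isotropic
subspace of $\fq'$ is maximal in $\fq$, so it contains $\fq_\eta$. By
continuity this holds for all regular $\eta$. If $\fq$ is reductive, the
$\fq_\eta$ include the Cartan subalgebras, which span $\fq$.
\end{proof}

For the rest of this section, $G$ is absolutely almost simple and $H$ is a
proper algebraic subgroup.

\begin{lemma}
\label{lem:bound}
For generic $\xi\in\fg^*$, the stabilizer $H_\xi$ is central in $G$. We have
$b(\fh)\le N$. If $\xi$ and $\xi|_\fh$ are regular and $\fh_\xi=0$, then
$b(\fh)=N$ if and only if the space $\{X\in\fg\mid\xi([X,\fh])=0\}$ is
isotropic for $\xi$.
\end{lemma}

\begin{proof}
For a torus acting on an irreducible variety, the stabilizer of a generic
point is the kernel of the action. Apply this to a maximal torus $T$ acting on
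$G/H$. The kernel lies in $\bigcap_g gHg\inv$, which is central. So $H$ meets
a generic conjugate of $T$ in a central subgroup, which proves the first
statement. For $\xi$ as in the last statement, $\fh$ embeds in the symplectic
space $\fg/\fg_\xi$, of dimension $2N$. Hence $b(\fh)\le N$. Equality means
that $\fh$ contains a Lagrangian subspace, or equivalently that its orthogonal
is isotropic.
\end{proof}

Let an algebraic group $H$ act on a variety $X$, over $k$ or over $\C$. We
call a point $x$ \emph{wandering} if, whenever $x_i\to x$ and $h_ix_i\to x$,
the sequence $h_i\in H$ has a convergent subsequence. A \emph{local invariant}
at $\xi\in\fg^*$ is a $k$-analytic function $f$ on a neighborhood $\Omega$ of
$\xi$ such that $f(h\eta)=f(\eta)$ whenever $h\in H$ and
$\eta,h\eta\in\Omega$. Note that $h$ is not required to be close to $1$. We
view $df(\xi)$ as an element of $\fg$, so that
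$\{f_1,f_2\}(\xi)=\xi([df_1(\xi),df_2(\xi)])$.

\begin{lemma}
\label{lem:slice}
Suppose that $b(\fh)<N$. Let $\xi\in\fg^*$ be wandering for $H$, with $H_\xi$
central in $G$, and with $\xi$ and $\xi|_\fh$ regular. Then there are local
invariants $f_1,f_2$ at $\xi$ such that $\{f_1,f_2\}(\xi)\ne0$.
\end{lemma}

\begin{proof}
Choose a small submanifold $S$ through $\xi$ complementary to the $H$-orbit,
and a small compact open subgroup $K'$ of $H$, so that $K'\times S\to\fg^*$ is
an open embedding. Since $\xi$ is wandering, it has a neighborhood
$\Omega\subset K'S$ such that $h\Omega\cap\Omega\ne\emptyset$ implies
$h\in K'H_\xi$. The group $H_\xi$ acts trivially on $\fg^*$. So every analytic
function on $S$, composed with the projection $\Omega\to S$, is a local
invariant. The differentials of these functions at $\xi$ fill out the space
$\{X\mid\xi([X,\fh])=0\}$, which is not isotropic by lemma~\ref{lem:bound}.
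\end{proof}

In \S\ref{sec:operators} we show that such a pair of invariants produces
large multiplicities in any representation that contains certain characters
attached to $\xi$. For condition (b) we will take $\xi$ elliptic, and it is
then automatically wandering. For condition (e) we must take $\xi$ regular
nilpotent, which is the reason for \S\ref{sec:wander}.

\section{Intertwining operators from invariant functions}
\label{sec:operators}

In this section $G$ is any connected reductive $k$-group. Let $\fo$ be the
ring of integers of $k$, and $\psi$ a character of $k$ of conductor $\fo$. For
an $\fo$-lattice $M\subset\fg$, let $M^*=\{\eta\in\fg^*\mid\eta(M)\subset\fo\}$.

Fix $\xi\in\fg^*$, and a lattice $\Lambda$ with
$[\Lambda,\Lambda]\subset2\Lambda$ and $\xi\in\Lambda^*$. For large $l$, the
set $K_l=\exp(p^l\Lambda)$ is a compact open subgroup of $G$. For large $n$,
$$
\chi_n(\exp Y)=\psi\bigl(p^{-8n}\xi(Y)\bigr)
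$$
is a character of $K_{5n}$, trivial on $K_{8n}$.

More generally, suppose that $M\subset p^{3n}\Lambda$ is a lattice, that
$\exp M$ is a group, and that $\exp Y\mapsto\psi(p^{-8n}\eta(Y))$ is a
character of it. The $\eta$ that give this character form a coset $C$ of
$p^{8n}M^*$, which we call its \emph{cell}. Let $e_C$ be the projection on the
corresponding eigenspace in a representation $\pi$. The cell of $\chi_n$ is
$\xi+p^{3n}\Lambda^*$. The following observation goes back to Howe \cite{ho}.

\begin{lemma}
\label{lem:cells}
If $e_{C'}\pi(g)e_C\ne0$, then $gC\cap C'\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $M,M'$ be the two lattices, and take $\eta\in C$, $\eta'\in C'$. The
characters defined by $g\eta$ and $\eta'$ agree on $\exp(gM\cap M')$. Hence
$g\eta-\eta'$ lies in $p^{8n}(gM\cap M')^*=p^{8n}gM^*+p^{8n}M'^*$.
\end{proof}

\begin{prop}
\label{prop:heis}
Let $H$ be a closed subgroup of $G$, with local invariants $f_1,f_2$ at $\xi$
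such that $\{f_1,f_2\}(\xi)\ne0$. There are integers $d_n\to\infty$ with the
following property for large $n$. Let $\pi$ be a unitary representation of a
subgroup of $G$ containing $H$ and $K_{3n}$, whose $\chi_n$-eigenspace
$\pi^{\chi_n}$ is nonzero. Then the closed $H$-subrepresentation $\Sigma$
generated by $\pi^{\chi_n}$ has $m(\Sigma)\ge d_n$.
\end{prop}

\begin{proof}
Put $X_i=df_i(\xi)$ and $c=\xi([X_1,X_2])$. After rescaling the $f_i$, we may
assume that $X_i\in\Lambda$ and that $\psi$ is nontrivial on $\Q_pc$. The
order $d_n$ of the root of unity $\zeta_n=\psi(p^{-2n}c)$ then tends to
infinity. Put
$$
u_i=\exp(p^{3n}X_i),\qquad M_i=p^{3n}\fo X_i+p^{5n}\Lambda.
$$
We have $[M_i,M_i]\subset2p^{8n}\Lambda$. By the Campbell--Hausdorff formula,
for large $n$ the set $\exp M_i$ is a group, and the logarithm identifies
$\exp M_i/K_{8n}$ with the abelian group $M_i/p^{8n}\Lambda$. So $\exp M_i$
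preserves $\pi^{\chi_n}$, and decomposes it into finitely many eigenspaces
whose cells lie in $\xi+p^{3n}\Lambda^*$. On the eigenspace with cell $C$, the
element $u_i$ acts by $\psi(p^{-5n}\eta(X_i))$, for any $\eta\in C$.

For $\eta\in\xi+p^{3n}\Lambda^*$, the error in the linear approximation to
$f_i$ at $\xi$ is $O(|p|^{6n})$. So for large $n$,
$$
\eta(X_i)\equiv f_i(\eta)-f_i(\xi)+\xi(X_i)\pmod{p^{5n}\fo}.
$$
Thus the eigenvalue of $u_i$ on a cell is determined by the value of $f_i$ at
any one of its points. If $hC\cap C'\ne\emptyset$ for some $h\in H$, then
$f_i$ takes a common value on $C$ and $C'$, and the two eigenvalues are equal.
By lemma~\ref{lem:cells}, distinct eigenspaces of $u_i$ in $\pi^{\chi_n}$
therefore generate orthogonal $H$-subrepresentations. Let $A_i$ act on each of
these by the corresponding eigenvalue. Then $A_i$ is a unitary operator of
finite order on $\Sigma$, which commutes with $H$ and agrees with $\pi(u_i)$
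on $\pi^{\chi_n}$.

For large $n$, the commutator $u_1u_2u_1\inv u_2\inv$ lies in
$\exp(p^{6n}[X_1,X_2]+p^{8n}\Lambda)$, so it acts on $\pi^{\chi_n}$ by
$\zeta_n$. Hence $A_1A_2=\zeta_nA_2A_1$ on $\pi^{\chi_n}$, and so on all of
$\Sigma$. If $\lambda$ is an eigenvalue of $A_1$, then $A_2$ permutes the
eigenspaces for $\lambda,\zeta_n\lambda,\dots,\zeta_n^{d_n-1}\lambda$
cyclically. These are $d_n$ orthogonal and mutually isomorphic
representations of $H$.
\end{proof}

\begin{lemma}
\label{lem:occurs}
Let $\pi$ be irreducible and admissible, let $\cO$ be maximal among the orbits
with $c_\cO(\pi)\ne0$, and let $\xi\in\cO$. Then $\pi^{\chi_n}\ne0$ for all
large $n$.
\end{lemma}

\begin{proof}
Near the identity, the character of $\pi$ is
$\sum c_{\cO'}(\pi)\widehat\mu_{\cO'}\circ\log$, where $\mu_{\cO'}$ is the
invariant measure on $\cO'$ and the Fourier transform is formed with $\psi$
\cite{hc}. So for large $n$,
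$$
\dim\pi^{\chi_n}=\sum_{\cO'}c_{\cO'}(\pi)\,
\mu_{\cO'}\bigl(p^{-8n}(\xi+p^{3n}\Lambda^*)\bigr).
$$
Multiplication by the square $p^{-8n}$ preserves each nilpotent orbit. For
large $n$, the set $\xi+p^{3n}\Lambda^*$ meets only those nilpotent orbits
whose closure contains $\cO$. By maximality, only the term $\cO'=\cO$ remains,
and it is nonzero.
\end{proof}

Theorem~\ref{thm:poisson} follows from this lemma and
proposition~\ref{prop:heis}.

\section{Wandering nilpotent elements}
\label{sec:wander}

In this section and the next we work over $\C$, and fix an embedding
$\bar k\subset\C$.

We first check that the notion of a wandering point is algebraic. Let $\bar H$
be a projective variety containing $H$ as an open subset. Let $\Gamma$ be the
closure in $\bar H\times X\times X$ of the set of all $(h,y,hy)$. Its Zariski
and classical closures agree. Let $Z\subset X\times X$ be the image of the
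part of $\Gamma$ lying over $\bar H\smallsetminus H$. Then $Z$ is Zariski
closed, and $x$ is wandering if and only if $(x,x)\notin Z$. So the wandering
points form a Zariski open set. If everything is defined over $k$, a $k$-point
of this set is also wandering in the $p$-adic sense, because $\bar H(k)$ is
compact.

Let $G$ now be connected and reductive, and identify $\fg$ with $\fg^*$ by an
invariant form $(\ ,\ )$. Let $H$ be a closed subgroup, not necessarily
connected, such that
\begin{equation}
\label{eq:noideal}
\fh\text{ contains no nonzero ideal of }\fg.
\end{equation}
Let $\cB$ be the variety of Borel subalgebras of $\fg$.

\begin{lemma}
\label{lem:borel}
If $H$ is reductive, then a Borel subgroup $B_H$ of $H^\circ$ has a finite
stabilizer at some point of $\cB$.
\end{lemma}

\begin{proof}
Suppose not. Let $T_H$ be a maximal torus of $B_H$, and $B$ a Borel subgroup
of $G$ containing $B_H$. On the open $B$-orbit in $\cB$, the stabilizers in
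$B$ are tori. So each point of this orbit is fixed by a $B_H$-conjugate of a
nontrivial subtorus of $T_H$. There are countably many subtori. Hence there
are a nontrivial subtorus $S$ and a component $Y$ of $\cB^S$ such that $B_HY$
is dense.

The component $Y$ is a flag variety of the centralizer $G^S$, and it is stable
under $B_H^S$. Therefore
\begin{align*}
\tfrac12\dim(\fg/\fg^S)=\dim\cB-\dim Y
&\le\dim B_H-\dim B_H^S\\
&=\tfrac12\dim(\fh/\fh^S).
\end{align*}
So $\fh$ contains all the weight spaces of $S$ in $\fg$ of nonzero weight. The
subalgebra that they generate is normalized by $\fg^S$, and is thus an ideal.
By \eqref{eq:noideal} it is zero. But then $\Lie S$ is central, which again
contradicts \eqref{eq:noideal}.
\end{proof}

For a reductive group acting linearly, a vector is \emph{stable} if it has a
closed orbit and a finite stabilizer. The stable vectors form the preimage of
an open subset of the affine quotient, and the group acts properly on them
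\cite[Chapter 1 and Corollary 2.5]{git}. In particular they are wandering.

\begin{prop}
\label{prop:wander}
Under the hypothesis \eqref{eq:noideal}, some nilpotent element of $\fg$ is
wandering for $H$. If $H$ is reductive, some nilpotent element is stable.
\end{prop}

\begin{proof}
We argue by induction on $\dim G$.

\textbf{Case 1 ($H$ reductive):}
Let $\mu\colon\fg\to\fh^*$ be the map $x\mapsto(x,\cdot)$. Choose a linear
form $\eta$ on $\Lie T_H$ with $\eta(d\lambda)\ne0$ for every nontrivial
cocharacter $\lambda$ of $T_H$. Extend it by zero on the root spaces of $\fh$.
Its $H^\circ$-orbit is closed, with stabilizer $T_H$.

By lemma~\ref{lem:borel}, there is $\fb\in\cB$ with $\fb\cap\fb_H=0$. Dually,
the nilradical of $\fb$ maps onto $\fb_H^*$. So there is a nilpotent $e$ such
that $\mu(e)$ agrees with $\eta$ on $\fb_H$. As $\eta$ is regular, $\mu(e)$ is
conjugate to $\eta$ under $B_H$.

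If $e$ were not stable, the Hilbert--Mumford criterion would give a nontrivial
cocharacter $\lambda$ of $H$ for which $e_0=\lim_{t\to0}\lambda(t)e$ exists.
Then $\mu(e_0)$ lies in the closed orbit of $\eta$ and is fixed by $\lambda$.
After conjugating, $\mu(e_0)=\eta$ and $\lambda$ is a cocharacter of $T_H$. The
nilpotent element $e_0$ lies in the derived algebra of the centralizer of
$\lambda$ in $\fg$, and $d\lambda$ lies in its center. So
$\eta(d\lambda)=(e_0,d\lambda)=0$, a contradiction.

\textbf{Case 2 ($H$ not reductive):}
Write $H=MR$, with $R$ the unipotent radical and $M$ reductive. By Borel and
Tits \cite{bt}, there is a proper parabolic subgroup $P=LU$ with $H\subset P$
and $R\subset U$. We choose the Levi subgroup $L$ to contain $M$. It is enough
to find a nilpotent element that is wandering for $MU$.

Consider the action of $M$ on the opposite nilradical $\fu^-$. By theorems of
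Rosenlicht and Richardson \cite[\S\S4, 7]{pv}, there is a dense open
$M$-stable subset $Y$ that has a smooth geometric quotient $Y\to Y/M$, and on
which all stabilizers are conjugate to one subgroup $S$. By generic
smoothness, we may assume that $M\times Y^S\to Y$ is smooth. Fix $w\in Y^S$.
We need two facts.

First, the pair $(L,S)$ satisfies \eqref{eq:noideal}. Indeed, an ideal of
$\fl$ contained in $\Lie S$ is contained in all its $M$-conjugates. So it
annihilates $\fu^-$, and also its dual $\fu$. It is then an ideal of $\fg$
contained in $\fh$.

Second, if $w_i\to w$ and $m_iw_i\to w$ with $m_i\in M$, then for large $i$
\begin{equation}
\label{eq:factor}
m_i=a_is_ib_i,\qquad s_i\in S,\quad a_i,b_i\to1\text{ in }M.
\end{equation}
For the map $M\times Y\to Y\times_{Y/M}Y$ is a submersion, so
$m_iw_i=a_i'w_i$ with $a_i'\to1$. Also $w_i=c_iw_i'$ with $c_i\to1$ and
$w_i'\in Y^S$, and the stabilizer of $w_i'$ is exactly $S$. Hence
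$m_i\in a_i'c_iSc_i\inv$.

Now let $\tilde\fg=\{(x,\fb)\in\fg\times\cB\mid x\in\fb\}$, and define
$\tilde\fl$ in the same way. The map
$$
\bigl(u,w',(y,\fb_L)\bigr)\longmapsto u\cdot(y+w',\ \fb_L+\fu^-)
$$
identifies $U\times\fu^-\times\tilde\fl$ with a $P$-stable open subset of
$\tilde\fg$. The group $U$ acts by translation on the first factor, and $L$
acts on all three factors by conjugation.

By induction there is a nilpotent $y\in\fl$ that is wandering for $S$. Any
lift $\tilde y\in\tilde\fl$ is also wandering for $S$. By \eqref{eq:factor},
the point $(w,\tilde y)$ is wandering for $M$. It follows that
$(1,w,\tilde y)$ is wandering for $MU$: given a sequence $u_im_i$ as in the
definition, the last two coordinates bound $m_i$, and the first coordinate
then bounds $u_i$.

This point lies in the irreducible subvariety of $\tilde\fg$ on which $x$ is
nilpotent. Since the wandering set is open, it contains a point $\tilde e$
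lying over a regular nilpotent element $e$. The map $\tilde\fg\to\fg$ is
proper and surjective, and $\tilde e$ is the only point over $e$. So if
$x_i\to e$ and $h_ix_i\to e$, any lifts satisfy $\tilde x_i\to\tilde e$ and
$h_i\tilde x_i\to\tilde e$. Thus $e$ is wandering.
\end{proof}

\section{The subalgebras with $b(\fh)=N$}
\label{sec:class}

Here we show that (c) implies (d). Let $\fg$ be simple, and let $\fh$ be a
proper algebraic subalgebra with $b(\fh)=N$. If $r=1$, then $\fh$ is a Cartan
subalgebra, a Borel subalgebra or the nilradical of one, and all three appear
in (d). So assume $r\ge2$.

By lemmas~\ref{lem:monotone} and~\ref{lem:bound}, every proper algebraic
subalgebra $\fq\supset\fh$ has $b(\fq)=N$. Hence $\fh$ contains the ideal of
$\fq$ spanned by its regular stabilizers. Recall that a maximal subalgebra of
$\fg$ is semisimple or parabolic.

We will use the formula of Ra\"\i s \cite{ra} for the index of a semidirect
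product with an abelian ideal $\fu$. In our notation it reads
\begin{equation}
\label{eq:rais}
b(\fl\ltimes\fu)=\dim\fu+b(\fl_w)\qquad\text{for generic }w\in\fu^*.
\end{equation}

\subsection{Semisimple overalgebras}
Suppose that $\fh$ lies in a proper semisimple subalgebra $\fm$. Then
$\fh=\fm$ by lemma~\ref{lem:monotone}, and $\dim B_H=b(\fh)=\dim\cB$. By
lemma~\ref{lem:borel}, $B_H$ has an open orbit on $\cB$. By the Borel--Weil
theorem, every finite-dimensional irreducible representation of $\fg$ is then
multiplicity free on $\fh$. Kr\"amer's theorem \cite{kr} says that the only
proper reductive subalgebras of simple algebras with this property are
$\fgl_{n-1}\subset\fsl_n$ and $\fso_{n-1}\subset\fso_n$, up to isomorphism of
pairs. Both appear in (d).

\subsection{Maximal parabolic overalgebras}

\begin{lemma}
\label{lem:parabolic}
A maximal parabolic subalgebra $\fp$ with $b(\fp)=N$ is the stabilizer of a
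line in $W$, for some identification of $\fg$ with $\fsl(W)$, $\fso(W)$ or
$\fsp(W)$.
\end{lemma}

\begin{proof}
First let $\fg=\fsl_n$. By duality we may assume that $\fp$ stabilizes a
subspace of dimension $j\le n/2$. Apply \eqref{eq:rais}, with
$\dim\fu=j(n-j)$. If $j<n/2$, then $\fl_w$ is isomorphic to a proper parabolic
subalgebra of $\fsl_{n-j}$. By lemma~\ref{lem:bound},
$$
b(\fp)\le j(n-j)+\tbinom{n-j}2=N-\tbinom j2,
$$
so $j=1$. If $n=2j$, then $\fl_w\cong\fsl_j$, and
$N-b(\fp)=(j-1)(j-2)/2$. So $j\le2$, and $j=2$ gives the stabilizer of an
isotropic line in $\fso_6$.

In the other types we use the theorem of Tauvel and Yu \cite{ty}, conjectured
by Panyushev, by which a proper parabolic subalgebra has index less than $r$.
The equation $b(\fp)=N$ says that $\dim\fu=r+\ind\fp$. Hence $\dim\fu<2r$.

For $G_2,F_4,E_6,E_7,E_8$, the least values of $\dim\fu$ are
$5,15,16,27,57$, and all are too large. For the stabilizer of an isotropic
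subspace of dimension $j$, we have $\dim\fu=j(4r-3j+1)/2$ in types $B_r$ and
$C_r$, and $\dim\fu=j(4r-3j-1)/2$ in type $D_r$, $r\ge4$. Apart from $j=1$,
the inequality leaves only $j=r=2$ in type $B_2=C_2$, and $j=r=4$ in type
$D_4$. These reduce to $j=1$ by the isomorphism $\fso_5\cong\fsp_4$ and by
triality.
\end{proof}

\subsection{Subalgebras stabilizing a line}
Three cases remain.

\textbf{Case 1 (Orthogonal):}
Let $\fh\subset\fp$, where $\fp$ is the stabilizer of an isotropic line in
$\fso_n$, $n\ge5$. Here $\fp=\fl\ltimes\fu$, with
$\fl=\fgl_1\oplus\fso_{n-2}$ and $\fu=\C^{n-2}$. Take a generic
$\eta\in\fp^*$ and put $w=\eta|_\fu$, so that $\fl_w=\fso_{n-3}$. The action
of $\exp\fu$ changes $\eta|_\fl$ by an arbitrary linear form vanishing on
$\fl_w$. So we may assume that $\eta$ vanishes on an $\fl_w$-stable complement
to $\fl_w$ in $\fl$. Then $\fp_\eta$ contains a Cartan subalgebra of
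$\fso_{n-3}$.

The ideal of $\fp$ that this generates is $\fso_{n-2}\ltimes\fu$. It is the
stabilizer of an isotropic vector, and has codimension one in $\fp$. So $\fh$
is this ideal or $\fp$.

\textbf{Case 2 (Heisenberg):}
Let $\fh\subset\fp$, where $\fp$ is the stabilizer either of a line in
$\fsp_{2r}$, or of a line and a hyperplane containing it in $\fsl_n$,
$n\ge3$. The nilradical is a Heisenberg algebra $\fu=\fu_1\oplus\fu_2$, with
center $\fu_2$ and with $\fu_1$ stable under the Levi subalgebra $\fl$. Let
$\fl_0\subset\fl$ be the kernel of the action on $\fu_2$. It is reductive and
of codimension one.

A generic $\eta\in\fp^*$ is nonzero on $\fu_2$, so after conjugation by
$\exp\fu$ it vanishes on $\fu_1$. Then $\fp_\eta$ contains a Cartan subalgebra
of $\fl_0$. The ideal that this generates is the Jacobi algebra
$\fl_0\ltimes\fu$. This is the stabilizer of a vector in the symplectic case,
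and of a nilpotent endomorphism of rank one in the linear case. Again $\fh$ is
this ideal or $\fp$.

\textbf{Case 3 (Linear):}
Let $\fg=\fsl(W)$, with $n=\dim W\ge3$, and suppose that $\fh$ stabilizes a
line $\ell$. By the proof of lemma~\ref{lem:parabolic}, every nonzero proper
$\fh$-stable subspace has dimension $1$ or $n-1$. The one exception is a plane
for $n=4$, and that is covered by case 1.

Suppose that $\fh$ also stabilizes a hyperplane. If the hyperplane contains
$\ell$, we are in case 2. If not, then $\fh\subset\fgl_{n-1}$, and equality
holds by lemma~\ref{lem:monotone}.

So suppose that there is no stable hyperplane. Then $\fh$ acts irreducibly on
$W/\ell$. Put $q=n-1$. The stabilizer of $\ell$ is $\fp=\fgl_q\ltimes\fu$,
with $\fu=\C^q$, and $N=q(q+1)/2$. The image $\fl$ of $\fh$ in $\fgl_q$ is
irreducible on $\fu$, so $\fh\cap\fu$ is $0$ or $\fu$.

If $\fh\cap\fu=0$, then $b(\fl)=N=b(\fgl_q)$, so $\fl=\fgl_q$. The element of
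$\fh$ lying over the identity of $\fgl_q$ is central in $\fh$, and acts on
$\ell$ and on $W/\ell$ by distinct scalars. One of its eigenspaces is then a
stable hyperplane, a contradiction.

Hence $\fh=\fl\ltimes\fu$, and \eqref{eq:rais} gives $b(\fl_w)=q(q-1)/2$.
Since $\fl$ is irreducible, it is the sum of a semisimple algebra $\fl'$ and a
space of scalars. Projection to $\fl'$ embeds $\fl_w$ in the stabilizer of the
line $\C w$, which is a proper subalgebra of $\fl'$. If $\fl'\ne\fsl_q$,
lemmas~\ref{lem:monotone} and~\ref{lem:bound} give
$$
b(\fl_w)<b(\fl')\le q(q-1)/2,
$$
a contradiction. So $\fh$ is $\fsl_q\ltimes\fu$ or $\fp$, that is, the
stabilizer of a vector or of a line. This proves that (c) implies (d).

\section{Proof of the classification completed}
\label{sec:completed}

\begin{proof}[Proof of theorem~\ref{thm:main}]
We have shown that (c) implies (d) and that (d) implies (a). Clearly (a)
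implies (b). For quasi-split $G$ it also implies (e), as the Steinberg
representation is generic and unitary. So assume that (c) fails, which by
lemma~\ref{lem:bound} means that $b(\fh)<N$. We show that (b) and (e) fail.

The group $G$ has an anisotropic maximal torus \cite[Theorem 6.21]{pr}. So the
elliptic regular elements form a nonempty open subset of $\fg^*$, which is
Zariski dense. By lemma~\ref{lem:bound}, we may choose such a $\xi$ with
$H_\xi$ central and $\xi|_\fh$ regular. Near a regular semisimple orbit,
$\fg^*$ is equivariantly a product of $G/G_\xi$ with a ball. As $G_\xi$ is
compact, $\xi$ is wandering for the whole of $G$.

Let $\pi_n$ be an irreducible quotient of $\cInd_{K_{5n}}^G\chi_n$. Then
$\pi_n^{\chi_n}\ne0$. For large $n$, lemma~\ref{lem:cells} shows that $\pi_n$
has a nonzero compactly supported matrix coefficient. So $\pi_n$ is
supercuspidal, and hence unitarizable. By lemma~\ref{lem:slice} and
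proposition~\ref{prop:heis}, $m(\pi_n|_H)\to\infty$. Thus (b) fails.

Now let $G$ be quasi-split and $\pi$ generic. There is a regular nilpotent
orbit $\cO$ with $c_\cO(\pi)\ne0$. This is Rodier's theorem, in the generality
given by \cite{mw} and, for $p=2$, by \cite{va}. The orbit $\cO$ is Zariski
dense in the nilpotent cone. So by proposition~\ref{prop:wander} it contains a
point $\xi$ that is wandering for $H$, over $\C$ and hence over $k$.

The stabilizer $H_\xi(\C)$ is compact and algebraic, so it is finite. It is
therefore central, since $G_\xi$ is the product of the center and a unipotent
group. It follows that $\cO\to\fh^*$ is a submersion at $\xi$. Moving $\xi$
slightly in $\cO$, we may assume that $\xi|_\fh$ is regular. If $\pi$ is
unitary, lemma~\ref{lem:slice}, lemma~\ref{lem:occurs} and
proposition~\ref{prop:heis} now give $m(\pi|_H)=\infty$. Thus (e) fails.
\end{proof}

In the last proof, stability controls the support of matrix coefficients on
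$H$. It plays a similar role in the work of Nelson and Venkatesh \cite{nv} on
real groups.

\begin{proof}[Proof of theorem~\ref{thm:hom}]
The two pairs in the statement are the reductive pairs in (d). For these, the
multiplicities for $\U(V)\supset\U(V)_v$ are at most one by \cite{agrs}. As in
\S\ref{sec:d-to-a}, one passes from this pair to $(G,H)$ through central
quotients and subgroups of finite index, so the multiplicities remain bounded.

For any other pair we have $b(\fh)<N$. Choose $\xi\in\cO$ as in the previous
proof. By proposition~\ref{prop:wander}, we may also assume that $\xi$ is
stable. Let $K'$ be a compact open subgroup of $H$ that contains $H_\xi$ and
stabilizes $\Lambda$. Put $C=\xi+p^{3n}\Lambda^*$. For large $n$, this cell
consists of stable points, and $hC\cap C\ne\emptyset$ implies $h\in K'$.

Let $\Sigma$ be the span of $\pi(K')\pi^{\chi_n}$. It is the sum of the
eigenspaces of $K_{5n}$ whose cells are $K'$-translates of $C$. Let $e$ be the
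projection of $\pi$ onto this sum. Give $\pi$ an inner product invariant under
the compact group $K'K_{3n}$, and apply proposition~\ref{prop:heis} with $K'$
in place of $H$. We find that $\Sigma$ has a direct summand
$\rho^{\oplus d_n}$, with $\rho$ an irreducible representation of $K'$.

For $v\in\pi$, consider the function $F_v(h)=e\,\pi(h)v$ on $H$. Suppose that
$v$ is fixed by $K_l$, with $l\ge3n$. By lemma~\ref{lem:cells}, $F_v(h)=0$
unless $h\inv K'C$ meets the compact set $p^{8n-l}\Lambda^*$. Since $K'C$ is a
compact set of stable points, $F_v$ has compact support. If $v\in\Sigma$, the
same lemma shows that $F_v$ is supported on $K'$, and $F_v(1)=v$. Hence
$v\mapsto F_v$ is an $H$-equivariant map from $\pi$ onto $\cInd_{K'}^H\Sigma$.

The representation $\cInd_{K'}^H\rho$ is finitely generated, so it has an
irreducible quotient $\sigma$. Then $\dim\Hom_H(\pi,\sigma)\ge d_n$, and
$d_n\to\infty$.
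\end{proof}

\begin{question}
Theorem~\ref{thm:poisson} uses invariants defined on a neighborhood of $\xi$
in $\fg^*$. If $H$ is not reductive and $\cO$ is not regular, an invariant
rational function on $\cO$ need not extend to such a neighborhood. Does
$m(\pi|_H)<\infty$ nevertheless imply that all $H$-invariant rational
functions on $\cO$ Poisson commute? For generic representations of the groups
in theorem~\ref{thm:main}, the arguments above show that it does.
\end{question}

\end{document}
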